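\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{times}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Boggio's estimate without positivity:\\ a sharp Hardy--Rellich inequality of every order\\ in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a ball, the positivity of Boggio's Green function yields a sharp weighted estimate for the
Dirichlet problem for $(-\Delta)^m$. We prove that this estimate holds with the same constant
in every open set of finite measure in $\R^n$, for all $m\ge1$ and $n\ge 2$, although the Green
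function may change sign. The weight is the $m$-th power of the classical torsion function.
For $m\ge2$, balls are the only connected extremal sets, up to null sets.
\end{abstract}

\section{Introduction}

The aim of this paper is to show that a sharp quantitative consequence of Boggio's formula
for the unit ball $B\subset\R^n$ survives in arbitrary open sets, for polyharmonic operators
of every order. Throughout, $n\ge2$, $m\in\N=\{1,2,\dots\}$, and functions are real valued.
\medskip

Boggio \cite{boggio} computed the Green function $G_m$ of $(-\Delta)^m$ in $B$ under Dirichlet
conditions, and his formula shows that $G_m>0$. It was extended to all real orders by Dipierro
and Grunau \cite{DG} and, independently, by Abatangelo, Jarohs and Salda\~na \cite{AJS}.
With $w_B(x):=(1-|x|^2)/(2n)$ one has
\begin{equation}\label{eq:const}
(-\Delta)^m\big(w_B^m\big)=c_{m,n},\qquad\mbox{where}\qquad
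c_{m,n}:=m!\,\prod_{j=0}^{m-1}\Big(1+\frac{2j}{n}\Big),
\end{equation}
so that $\int_BG_m(x,y)\,dy=w_B(x)^m/c_{m,n}$. Since $G_m$ is symmetric and positive, the
inequality $2f(x)f(y)\le f(x)^2+f(y)^2$ gives
\begin{equation}\label{eq:boggio}
\int_B\int_BG_m(x,y)f(x)f(y)\,dx\,dy\le\frac1{c_{m,n}}\int_Bf^2\,w_B^m\,dx,
\end{equation}
with equality for constant $f$. We call \eqref{eq:boggio} \emph{Boggio's estimate}.

Its right hand side makes sense in any open set $\Omega$ of finite measure, if $w_B$ is replaced
by the \emph{torsion function} $w_\Omega$. This is the solution of
$$
-\Delta w_\Omega=1\mbox{ in }\Omega,\qquad w_\Omega\in H^1_0(\Omega),
$$
and it is smooth and positive in $\Omega$. The derivation of \eqref{eq:boggio}, however, breaks
down for $m\ge2$, for two reasons:
\begin{itemize}
\item the Green function may change sign, already for $m=2$ in ellipses, see \cite{GGS} and the
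references there;
\item $(-\Delta)^m(w_\Omega^m)$ is no longer constant, and it involves second and higher
derivatives of $w_\Omega$, which are unbounded in rough domains.
\end{itemize}
We shall show that the estimate itself remains true. Let $H^m_0(\Omega)$ be the closure of
$C_0^\infty(\Omega)$ in $H^m(\R^n)$. For $s>0$ we write, with the unitary Fourier transform,
$$
E_s(u):=\int_{\R^n}|\xi|^{2s}|\hat u(\xi)|^2\,d\xi,\qquad\mbox{so that}\qquad
E_m(u)=\int_{\R^n}|\nabla^mu|^2\,dx .
$$
Our main result is the following inequality of Hardy--Rellich type. No regularity or boundedness
of $\Omega$ is assumed, and the weight need not satisfy any boundary condition.

\begin{theorem}\label{TH}
Let $\Omega\subset\R^n$ be open and let $\tau\in C^2(\Omega)$ satisfy $\tau>0$ and
$-\Delta\tau\ge1$ in $\Omega$. Then, for every $m\in\N$ and every $u\in H^m_0(\Omega)$,
\begin{equation}\label{eq:main}
\int_\Omega|\nabla^mu|^2\,dx\ \ge\ c_{m,n}\int_\Omega\frac{u^2}{\tau^m}\,dx .
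\end{equation}
Equality holds for $\Omega=B$, $\tau=w_B$ and $u=w_B^m$.

Conversely, let $m\ge2$, let $\Omega$ be connected, and assume that equality holds for some
$u\ne0$. Then there is a ball $B_R(x_0)\supset\Omega$ with $|B_R(x_0)\setminus\Omega|=0$, one has
$\tau=(R^2-|x-x_0|^2)/(2n)$, and $u$ is a multiple of $\tau^m$.
\end{theorem}

By duality, Theorem~\ref{TH} is Boggio's estimate in general domains.

\begin{corollary}\label{cor:green}
Let $\Omega$ be open, $0<|\Omega|<\infty$, and let $f\in L^2(\Omega,w_\Omega^m\,dx)$. Then
$(-\Delta)^mu=f$ has a unique weak solution $u\in H^m_0(\Omega)$, and
\begin{equation}\label{eq:green}
c_{m,n}\int_\Omega\frac{u^2}{w_\Omega^m}\,dx\ \le\ \int_\Omega fu\,dx\ \le\
\frac1{c_{m,n}}\int_\Omega f^2\,w_\Omega^m\,dx .
\end{equation}
\end{corollary}

Thus one second order problem controls the Dirichlet problems of all orders, with no loss in
balls. This is useful because symmetrisation, which does not preserve $H^m_0$ for $m\ge2$, can be
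applied to $w_\Omega$. We illustrate this for the torsional rigidity and the first eigenvalue,
$$
T_m(\Omega):=\sup_{0\ne u\in C_0^\infty(\Omega)}\frac{\big(\int_\Omega u\,dx\big)^2}{E_m(u)},
\qquad
\lambda_s(\Omega):=\inf_{0\ne u\in C_0^\infty(\Omega)}\frac{E_s(u)}{\int_\Omega u^2\,dx}.
$$

\begin{corollary}\label{cor:iso}
Let $\Omega$ be open with $0<|\Omega|<\infty$. Let $B^\sharp$ and $B^*$ be balls with
$T_1(B^\sharp)=T_1(\Omega)$ and $|B^*|=|\Omega|$.
\begin{enumerate}
\item[(i)] For every $m\in\N$,
\begin{equation}\label{eq:SV}
T_m(\Omega)\ \le\ \frac1{c_{m,n}}\int_\Omega w_\Omega^m\,dx\ \le\ T_m(B^\sharp)\ \le\ T_m(B^*).
\end{equation}
If $m\ge2$ and $T_m(\Omega)=T_m(B^\sharp)$, then $\Omega$ is a ball up to a null set.
\item[(ii)] For every $m\in\N$ and every real $s\ge1$,
$$
\lambda_m(\Omega)>2^{-n/2}\,\lambda_m(B^*),\qquad
\lambda_s(\Omega)>e^{-2}\,2^{-n/2}\,\lambda_s(B^*).
$$
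\end{enumerate}
\end{corollary}

By (i), the ball maximises $T_m$ even among sets of given \emph{classical} torsional rigidity,
which is stronger than the corresponding statement at given volume. In (ii), the factors do not
depend on the order.
\medskip

For $m=1$, inequality \eqref{eq:main} is the classical consequence of Picone's identity. It
underlies the use of $1/w_\Omega$ as an effective potential in \cite{ADJMF}; see also the
torsional Hardy inequalities of Brasco and Ruffini \cite{BR}. Iterating the weighted first order
inequality for each partial derivative gives \eqref{eq:main} with the constant $m!$. This falls
short of $c_{m,n}$ by a factor which grows faster than exponentially in $m$, and it has no sharp
consequence for $m\ge2$.

Sharp higher order inequalities are known for special weights, such as powers of $|x|$ \cite{DH}
or of the distance to the boundary of a convex set \cite{owen}; see also \cite{HY}. For power
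weights it is known that Hardy constants improve on curl-free fields \cite{HT}. We exploit the
same effect, for a weight about which nothing is known except a bound on its Laplacian.

For $m=2$, the inequality $T_2(\Omega)\le T_2(B^*)$ is due to Ashbaugh, Bucur, Laugesen and
Leylekian \cite{ABLL}. Rayleigh's conjecture $\lambda_2(\Omega)\ge\lambda_2(B^*)$ was proved for
$n=2,3$ in \cite{nad,AB} and recently for $n\ge4$ in \cite{sur,DSZ1,DSZ2}. The last three papers
also reduce a fourth order problem to a second order one by adding divergences and completing
squares. They use a nonlinear function of $u$ and $|\nabla u|$, whereas our identities are
quadratic in $u$ and can be iterated to any order. For $m\ge3$ the existence of optimal shapes is
studied in \cite{ley}.

Two limitations should be stated. Corollary~\ref{cor:iso}(ii) gives the analogue of Rayleigh's
conjecture for higher orders only up to a factor, and we do not prove that conjecture. Also, while
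\eqref{eq:boggio} extends to all real orders by \cite{DG,AJS}, we prove the sharp inequality in
general domains only for integer orders.
\medskip

The paper is structured as follows. In Section~\ref{sec:alg} we introduce the trace-free part of
$\nabla^ju$ and derive three differential identities for it. In Section~\ref{sec:step} we prove a
sharp weighted inequality between two consecutive trace-free derivatives. The decisive point is
that all terms containing the gradient of the weight cancel, and that its Hessian enters only
through the trace. In Section~\ref{sec:proof} we prove Theorem~\ref{TH} and the corollaries.

\section{Trace-free derivatives}\label{sec:alg}

We represent trace-free symmetric tensors of rank $j\ge0$ by the space $\HH_j$ of homogeneous
harmonic polynomials of degree $j$ in an auxiliary variable $y\in\R^n$. The algebra in
Lemma~\ref{le:alg} is classical, see e.g.\ \cite{BT}. We include the proof because the
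normalisation matters.

Put $A_0:=1$, $B_0:=0$ and, for $j\ge1$,
\begin{equation}\label{eq:AB}
\nu_j:=n+2j-2,\qquad B_j:=\frac{j}{\nu_j}\in\Big(0,\frac12\Big],\qquad A_j:=1-B_j .
\end{equation}
For $p\in\R^n$ we write $\partial_p:=p\cdot\nabla_y$ and define $p^+:\HH_j\to\HH_{j+1}$ by
$$
p^+h:=(p\cdot y)\,h-\frac{|y|^2}{\nu_j}\,\partial_ph ,
$$
where the last term is omitted for $j=0$. This polynomial is harmonic, since
$\Delta_y((p\cdot y)h)=2\partial_ph$ and $\Delta_y(|y|^2\partial_ph)=2\nu_j\partial_ph$.
Finally, let
$$
Z_j(\xi):=(\xi^+)^j\,1\in\HH_j,\qquad \xi\in\R^n,
$$
and $Z_{-1}:=0$. Then $Z_j$ is an $\HH_j$-valued homogeneous polynomial of degree $j$ in $\xi$.

\begin{lemma}\label{le:alg}
There are scalar products $\langle\cdot,\cdot\rangle$ on the spaces $\HH_j$ with the following
properties. If $p^-:\HH_{j+1}\to\HH_j$ denotes the adjoint of $p^+$, then, for all $j\ge0$ and
$p,\xi\in\R^n$,
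\begin{gather}
\|p^+\|=\|p^-\|\le|p|,\label{eq:norm}\\
\xi^-Z_{j+1}(\xi)=|\xi|^2Z_j(\xi),\qquad |Z_j(\xi)|=|\xi|^j,\label{eq:lower}\\
(p\cdot\xi)\,Z_j(\xi)=A_j\,p^-Z_{j+1}(\xi)+B_j\,|\xi|^2\,p^+Z_{j-1}(\xi).\label{eq:rec}
\end{gather}
\end{lemma}

\begin{proof}
We start from the Fischer product $[f,g]:=(f(\nabla_y)g)(0)$ on polynomials, for which
multiplication by $p\cdot y$ is adjoint to $\partial_p$. Multiples of $|y|^2$ are then orthogonal
to harmonic polynomials. Hence $p^+$ is adjoint to $\partial_p:\HH_{j+1}\to\HH_j$, and two
harmonic polynomials coincide if they are congruent modulo $|y|^2$. The latter fact shows that
$p^+\xi^+=\xi^+p^+$ and that
\begin{equation}\label{eq:comm}
\partial_p\,\xi^+h=(p\cdot\xi)\,h+\xi^+\partial_ph-\frac2{\nu_j}\,p^+\partial_\xi h,
\qquad h\in\HH_j,
\end{equation}
where only the first term is present for $j=0$.

The positive numbers $a_j:=(j+1)A_j$ satisfy
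\begin{equation}\label{eq:aj}
a_0=1,\qquad a_j=1+\Big(1-\frac2{\nu_j}\Big)a_{j-1}\quad\mbox{for }j\ge1 .
\end{equation}
Indeed, $\nu_ja_j=(j+1)(n+j-2)$ and $(\nu_j-2)a_{j-1}=j(n+j-3)$, and the difference is $\nu_j$.
On $\HH_j$ we define
$$
\langle f,g\rangle:=\frac{[f,g]}{a_0\cdots a_{j-1}},\qquad\mbox{so that}\qquad
p^-=\frac1{a_j}\,\partial_p\quad\mbox{on }\HH_{j+1}.
$$

For $|p|=1$, $j\ge1$ and $h\in\HH_j$, formula \eqref{eq:comm} gives
$$
[p^+h,p^+h]=[h,h]+\Big(1-\frac2{\nu_j}\Big)[\partial_ph,\partial_ph].
$$
Here $\nu_j\ge2$, and $\partial_p$ on $\HH_j$ has the same Fischer operator norm as $p^+$ on
$\HH_{j-1}$. By induction and \eqref{eq:aj} we get $[p^+h,p^+h]\le a_j[h,h]$ for all $j\ge0$.
This is \eqref{eq:norm}.

Next we claim that
\begin{equation}\label{eq:dZ}
\partial_pZ_{j+1}(\xi)=(j+1)\Big((p\cdot\xi)\,Z_j(\xi)-B_j\,|\xi|^2\,p^+Z_{j-1}(\xi)\Big).
\end{equation}
For $p=\xi$ this reads $\partial_\xi Z_{j+1}=a_j|\xi|^2Z_j$. The claim is clear for $j=0$. If it
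holds for $j-1$, then \eqref{eq:comm} with $h=Z_j(\xi)$ yields
$$
\partial_pZ_{j+1}=(j+1)(p\cdot\xi)\,Z_j-\Big(jB_{j-1}+\frac{2a_{j-1}}{\nu_j}\Big)|\xi|^2\,p^+Z_{j-1}.
$$
Since $jB_{j-1}=j-a_{j-1}$, the bracket equals $j+1-a_j=(j+1)B_j$ by \eqref{eq:aj}. This proves
\eqref{eq:dZ}, and with it \eqref{eq:rec} and the first formula in \eqref{eq:lower}. The second
one follows from $|Z_{j+1}|^2=\langle Z_j,\xi^-Z_{j+1}\rangle=|\xi|^2|Z_j|^2$.
\end{proof}

We now replace $\xi$ by $-\nabla_x$. For $u\in C_0^\infty(\R^n)$ we define the functions
$$
v_j:=Z_j(-\nabla)u:\R^n\to\HH_j,\qquad z_{j+1}:=-\Delta v_j:\R^n\to\HH_j,\qquad j\ge0 .
$$
Up to sign and normalisation, $v_j$ is the trace-free part of $\nabla^ju$. We have $v_0=u$, and
\eqref{eq:lower} and Plancherel's theorem show that
\begin{equation}\label{eq:planch}
\int_{\R^n}|v_m|^2\,dx=E_m(u).
\end{equation}
With the standard basis $e_1,\dots,e_n$ of $\R^n$, we also define the vector fields
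$$
J_j:=\big(\langle e_i^+v_j,v_{j+1}\rangle\big)_{i=1}^n\quad(j\ge0),\qquad
K_j:=\big(\langle e_i^-v_j,z_j\rangle\big)_{i=1}^n\quad(j\ge1).
$$
From now on, $\partial_i$ stands for $\partial/\partial x_i$.

\begin{lemma}\label{le:div}
For $j\ge1$ we have
\begin{align}
\dv J_{j-1}&=\langle v_{j-1},z_j\rangle-|v_j|^2,\label{eq:d1}\\
\dv(J_j+K_j)&=|z_j|^2-|v_{j+1}|^2,\label{eq:d2}\\
\nabla|v_j|^2&=2\,(B_jK_j-A_jJ_j).\label{eq:d3}
\end{align}
\end{lemma}

\begin{proof}
The definition of $Z_j$, the first formula in \eqref{eq:lower}, and \eqref{eq:rec} are polynomial
identities in $\xi$. They translate into
$$
\sum_ie_i^+\partial_iv_{j-1}=-v_j,\qquad \sum_ie_i^-\partial_iv_j=z_j,\qquad
\partial_iv_j=B_j\,e_i^+z_j-A_j\,e_i^-v_{j+1}.
$$
The first two relations give \eqref{eq:d1}, and the third gives \eqref{eq:d3}. Applying $-\Delta$
to the first one, we find $\sum_ie_i^+\partial_iz_j=-z_{j+1}$. Hence
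$\dv K_j=|z_j|^2-\langle v_j,z_{j+1}\rangle$. Adding \eqref{eq:d1} with $j+1$ in place of $j$, we
obtain \eqref{eq:d2}.
\end{proof}

\section{A sharp inequality between consecutive orders}\label{sec:step}

In this section $\Omega$ and $\tau$ are as in Theorem~\ref{TH}, and $u\in C_0^\infty(\Omega)$.
We set
$$
t:=n\tau,\qquad q:=-\nabla t,\qquad\mbox{so that}\qquad \dv q\ge n .
$$
In the model case $\tau=w_B$ one has $q(x)=x$. For $j\ge0$ and $k\in\R$ let
$$
I_j(k):=\int_\Omega t^{-k}|v_j|^2\,dx,\qquad D_j(k):=I_{j+1}(k-1)-k(n+2j)\,I_j(k).
$$
The core of the paper is the following statement.

\begin{proposition}\label{prop:step}
For every integer $j\ge0$ and every real $k>0$ we have $D_j(k)\ge0$, that is,
$$
\int_\Omega t^{1-k}\,|v_{j+1}|^2\,dx\ \ge\ k\,(n+2j)\int_\Omega t^{-k}\,|v_j|^2\,dx .
$$
\end{proposition}

The proof is by induction on $j$. It uses the two quantities
$$
P_{j,k}:=v_{j+1}-\frac kt\,q^+v_j,\qquad
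Q_{j,k}:=z_j+\frac kt\,q^-v_j-\frac{(k+1)\nu_j}{t}\,v_{j-1},
$$
the second of which is defined for $j\ge1$. They are chosen so as to vanish in the model case for
$u=t^{j+k}$. All integrands below have compact support in $\Omega$. We shall repeatedly use that
\begin{equation}\label{eq:ibp}
\int_\Omega t^{-\ell}\,\dv X\,dx=-\ell\int_\Omega t^{-\ell-1}\,q\cdot X\,dx
\end{equation}
for $\ell\in\R$ and compactly supported $X\in C^1(\Omega,\R^n)$. For $X=|v_j|^2q$ and $\ell=k$
this gives
\begin{equation}\label{eq:picone}
\int_\Omega\Big(t^{-k}\,q\cdot\nabla|v_j|^2+k\,t^{-k-1}|q|^2|v_j|^2\Big)dx
=-\int_\Omega(\dv q)\,t^{-k}|v_j|^2\,dx .
\end{equation}

The start of the induction is a weighted form of Picone's identity.

\begin{lemma}\label{le:start}
For $k>0$ we have
$$
D_0(k)=\int_\Omega t^{1-k}|P_{0,k}|^2\,dx+k\int_\Omega(\dv q-n)\,t^{-k}u^2\,dx .
$$
\end{lemma}

\begin{proof}
Since $P_{0,k}=-Z_1(\nabla u+k\,u\,q/t)$, formula \eqref{eq:lower} gives
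$$
t^{1-k}|P_{0,k}|^2=t^{1-k}|v_1|^2+k\Big(t^{-k}\,q\cdot\nabla(u^2)+k\,t^{-k-1}|q|^2u^2\Big).
$$
We integrate and use \eqref{eq:picone} with $j=0$.
\end{proof}

The next lemma bounds each deficit from below by the preceding one.

\begin{lemma}\label{le:ind}
Let $j\ge1$, $k>0$ and $b:=2kB_j/(k+1)$. Then $0<b<1$ and
\begin{equation}\label{eq:ind}
D_j(k)\ \ge\ 2jk\,D_{j-1}(k+1)+\int_\Omega t^{1-k}\Big((1-b)|P_{j,k}|^2+b\,|Q_{j,k}|^2\Big)dx .
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $b$ follow from \eqref{eq:AB}. We put $\gamma:=(k+1)\nu_j$ and note that
\begin{equation}\label{eq:bg}
b\gamma=2jk,\qquad D_{j-1}(k+1)=I_j(k)-\gamma\,I_{j-1}(k+1).
\end{equation}
We expand the squares and use $|q^\pm v_j|\le|q|\,|v_j|$, which holds by \eqref{eq:norm}. Since
$\langle q^-v_j,v_{j-1}\rangle=q\cdot J_{j-1}$, we get
\begin{align*}
|P_{j,k}|^2&\le|v_{j+1}|^2-\frac{2k}t\,q\cdot J_j+\frac{k^2}{t^2}|q|^2|v_j|^2,\\
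|Q_{j,k}|^2&\le|z_j|^2+\frac{2k}t\,q\cdot K_j+\frac{k^2}{t^2}|q|^2|v_j|^2\\
&\qquad-\frac{2\gamma}t\Big(\langle z_j,v_{j-1}\rangle+\frac kt\,q\cdot J_{j-1}\Big)
+\frac{\gamma^2}{t^2}|v_{j-1}|^2 .
\end{align*}
Let $S$ denote the integral in \eqref{eq:ind}. It follows that
\begin{equation}\label{eq:S}
S\le I_{j+1}(k-1)+M_1-2b\gamma\,M_2+b\gamma^2\,I_{j-1}(k+1),
\end{equation}
where
\begin{align*}
M_1&:=\int_\Omega\Big(b\,t^{1-k}\big(|z_j|^2-|v_{j+1}|^2\big)
+2k\,t^{-k}\,q\cdot\big(bK_j-(1-b)J_j\big)\\
&\hspace{7cm}+k^2\,t^{-k-1}|q|^2|v_j|^2\Big)dx,\\
M_2&:=\int_\Omega\Big(t^{-k}\langle z_j,v_{j-1}\rangle+k\,t^{-k-1}\,q\cdot J_{j-1}\Big)dx .
\end{align*}
By \eqref{eq:d1} and \eqref{eq:ibp} with $\ell=k$ we have
\begin{equation}\label{eq:M2}
M_2=I_j(k).
\end{equation}

We turn to $M_1$. By \eqref{eq:d2} and \eqref{eq:ibp} with $\ell=k-1$,
$$
\int_\Omega t^{1-k}\big(|z_j|^2-|v_{j+1}|^2\big)dx=(1-k)\int_\Omega t^{-k}\,q\cdot(J_j+K_j)\,dx .
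$$
After this substitution, the coefficients of $t^{-k}q\cdot K_j$ and $t^{-k}q\cdot J_j$ in $M_1$
are, respectively,
$$
b(1-k)+2kb=b(k+1)=2kB_j,\qquad b(1-k)-2k(1-b)=b(k+1)-2k=-2kA_j .
$$
This is the reason for our choice of $b$: by \eqref{eq:d3}, the two terms combine to
$k\,t^{-k}q\cdot\nabla|v_j|^2$. Therefore \eqref{eq:picone} gives
\begin{equation}\label{eq:M1}
M_1=-k\int_\Omega(\dv q)\,t^{-k}|v_j|^2\,dx\le-kn\,I_j(k).
\end{equation}

Inserting \eqref{eq:M2} and \eqref{eq:M1} into \eqref{eq:S} and using \eqref{eq:bg}, we arrive at
\begin{align*}
S&\le I_{j+1}(k-1)-k(n+4j)\,I_j(k)+2jk\gamma\,I_{j-1}(k+1)\\
&=D_j(k)-2jk\,D_{j-1}(k+1),
\end{align*}
which is \eqref{eq:ind}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
By Lemma~\ref{le:start}, $D_0(k)\ge0$ for all $k>0$. If $D_{j-1}\ge0$ on $(0,\infty)$, then
Lemma~\ref{le:ind} shows that $D_j(k)\ge2jk\,D_{j-1}(k+1)\ge0$ for all $k>0$.
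\end{proof}

\section{Proof of Theorem~\ref{TH} and of its corollaries}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{TH}]
We keep the notation of Section~\ref{sec:step} and first take $u\in C_0^\infty(\Omega)$. Put
$$
C_j:=\prod_{i=j}^{m-1}(m-i)(n+2i),\qquad 0\le j\le m,
$$
so that $C_m=1$ and $C_0=n^mc_{m,n}$. Then
$$
C_{j+1}\,D_j(m-j)=C_{j+1}\,I_{j+1}(m-j-1)-C_j\,I_j(m-j).
$$
We sum over $j$. Since $I_m(0)=E_m(u)$ by \eqref{eq:planch}, we obtain
\begin{equation}\label{eq:tel}
E_m(u)=c_{m,n}\int_\Omega\frac{u^2}{\tau^m}\,dx+\sum_{j=0}^{m-1}C_{j+1}\,D_j(m-j).
\end{equation}
Now Proposition~\ref{prop:step} gives \eqref{eq:main}. For $m\ge2$ we keep the terms $j=0$ and
$j=1$ in \eqref{eq:tel}. By Lemmas~\ref{le:start} and~\ref{le:ind} there is
$\varepsilon=\varepsilon(m,n)>0$ such that
\begin{equation}\label{eq:rem}
\begin{split}
E_m(u)\ge{}& c_{m,n}\int_\Omega\frac{u^2}{\tau^m}\,dx\\
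&+\varepsilon\int_\Omega\Big((\dv q-n)\,t^{-m}u^2+t^{1-m}|P_{0,m}|^2+t^{2-m}|P_{1,m-1}|^2\Big)dx .
\end{split}
\end{equation}
The integrands on the right are nonnegative and contain derivatives of $u$ of order at most two.
By approximation and Fatou's lemma, \eqref{eq:main} and \eqref{eq:rem} extend to all
$u\in H^m_0(\Omega)$.

The function $w_B^m$ belongs to $H^m_0(B)$, and \eqref{eq:const} gives
$E_m(w_B^m)=c_{m,n}\int_Bw_B^m\,dx$. This is equality in \eqref{eq:main}.

Finally, let $m\ge2$, let $\Omega$ be connected and let $u\ne0$ give equality. Then the three
terms in the last integral of \eqref{eq:rem} vanish almost everywhere. Since
$|P_{0,m}|=t^m|\nabla(u/t^m)|$, we have $u=Ct^m$ in $\Omega$ with a constant $C\ne0$. The first
term then gives $\Delta t=-n$. From $v_1=Cm\,t^{m-1}q^+1$ and $v_2=-\sum_ie_i^+\partial_iv_1$ we
compute
$$
P_{1,m-1}=Cm\,t^{m-1}\sum_{i,l}\partial_i\partial_lt\;e_i^+e_l^+1
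=Cm\,t^{m-1}\sum_{i,l}\partial_i\partial_lt\,\Big(y_iy_l-\frac{\delta_{il}}n|y|^2\Big).
$$
So the trace-free part of $\nabla^2t$ vanishes, and $\nabla^2t=-\mathrm{Id}$. As $t>0$ and
$\Omega$ is connected, there are $x_0\in\R^n$ and $R>0$ with $t=(R^2-|x-x_0|^2)/2$ and
$\Omega\subset B_R(x_0)$.

The function $u$ lies in $H^1(\R^n)$ and vanishes outside $\Omega$. Dividing it by
$(R^2-|x-x_0|^2)^m$, we see that the characteristic function of $\Omega$ belongs to
$H^1_{\rm loc}(B_R(x_0))$. It is therefore constant almost everywhere in this ball, and
$|B_R(x_0)\setminus\Omega|=0$.
\end{proof}

For the corollaries, let $0<|\Omega|<\infty$ and $w:=w_\Omega$. We recall that
$T_1(\Omega)=\int_\Omega w\,dx$. We also use Talenti's differential inequality \cite{talenti}:
the distribution function $\mu(h):=|\{w>h\}|$ satisfies
\begin{equation}\label{eq:talenti}
-\mu'(h)\ge n^2\,|B|^{2/n}\,\mu(h)^{1-2/n}\qquad\mbox{for a.e. }h\in(0,\sup w).
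\end{equation}
The following consequences are known. The last one is a reverse H\"older inequality, see
\cite{CR} and the references there. We recall its short proof, which is Chiti's crossing argument
\cite{chiti}.

\begin{lemma}\label{le:torsion}
We have $\sup w\le\sup w_{B^*}$ and $|B^\sharp|\le|B^*|$. Moreover, for all $m\in\N$,
$$
\int_\Omega w^m\,dx\le\int_{B^\sharp}w_{B^\sharp}^m\,dx .
$$
\end{lemma}

\begin{proof}
Since $\mu$ is nonincreasing, \eqref{eq:talenti} shows that
$$
\Phi(h):=\big(\mu(h)/|B|\big)^{2/n}+2nh
$$
is nonincreasing on $[0,\sup w)$. The torsion function of a ball of radius $R$ has the
distribution function $\mu_R(h)=|B|(R^2-2nh)_+^{n/2}$. Let $R^*$ and $R^\sharp$ be the radii of
$B^*$ and $B^\sharp$. From $\Phi\le\Phi(0)=(R^*)^2$ we get $\mu\le\mu_{R^*}$, and this implies the
first two claims.

The monotonicity of $\Phi$ also yields an $h_0\ge0$ such that $\mu\ge\mu_{R^\sharp}$ on $(0,h_0)$
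and $\mu\le\mu_{R^\sharp}$ on $(h_0,\infty)$. By the choice of $B^\sharp$, these two functions have
the same integral. Hence
$$
\int_\Omega w^m\,dx-\int_{B^\sharp}w_{B^\sharp}^m\,dx
=m\int_0^\infty\big(h^{m-1}-h_0^{m-1}\big)\big(\mu(h)-\mu_{R^\sharp}(h)\big)\,dh\le0 ,
$$
as claimed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:green}]
We apply Theorem~\ref{TH} with $\tau=w$. Since $w$ is bounded, $E_m^{1/2}$ is an equivalent norm
on $H^m_0(\Omega)$. For $\varphi\in H^m_0(\Omega)$ we have
\begin{equation}\label{eq:CS}
\Big(\int_\Omega f\varphi\,dx\Big)^2\le\int_\Omega f^2w^m\,dx\int_\Omega\frac{\varphi^2}{w^m}\,dx
\le\frac{E_m(\varphi)}{c_{m,n}}\int_\Omega f^2w^m\,dx .
\end{equation}
The Riesz representation theorem gives a unique weak solution $u$, and
$E_m(u)=\int_\Omega fu\,dx$. The two inequalities in \eqref{eq:green} now follow from
\eqref{eq:main} and from \eqref{eq:CS} with $\varphi=u$.
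\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iso}]
(i) The first inequality in \eqref{eq:SV} is \eqref{eq:CS} with $f=1$. By \eqref{eq:const} it is
an equality for balls. The other two inequalities therefore follow from Lemma~\ref{le:torsion}.

Suppose that $m\ge2$ and $T_m(\Omega)=T_m(B^\sharp)$. Then equality holds throughout
\eqref{eq:CS} when $f=1$ and $\varphi=u$ is the corresponding solution. So $u$ is a nonzero
multiple of $w^m$, and it gives equality in \eqref{eq:main}. Its restriction to a component
$\Omega_i$ of $\Omega$ lies in $H^m_0(\Omega_i)$, so equality holds on each component. By
Theorem~\ref{TH}, each $\Omega_i$ is a ball of some radius $R_i$ up to a null set, and $w$
coincides in $\Omega_i$ with the torsion function of that ball. By scaling,
$$
\sum_i\big(R_i/R^\sharp\big)^{n+2}=1=\sum_i\big(R_i/R^\sharp\big)^{n+2m}.
$$
As $m\ge2$, there is only one component.

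(ii) By scaling we may assume $B^*=B$, so that $w\le1/(2n)$ by Lemma~\ref{le:torsion}. Then
\eqref{eq:main} gives
$$
\lambda_m(\Omega)\ge\Lambda_m:=(2n)^mc_{m,n}=\prod_{k=1}^m\beta_k,\qquad\beta_k:=2k(n+2k-2).
$$
In $B$ we use the test function $(1-|x|^2)^m$. By \eqref{eq:const}, Euler's Beta integral and
$\sum_{k=m+1}^{2m}1/k<\log2$, we find
$$
\lambda_m(B)\le\Lambda_m\,\frac{\int_B(1-|x|^2)^m\,dx}{\int_B(1-|x|^2)^{2m}\,dx}
=\Lambda_m\prod_{k=m+1}^{2m}\Big(1+\frac n{2k}\Big)<2^{n/2}\,\Lambda_m .
$$
This proves the first claim.

Now let $m\le s<m+1$. By H\"older's inequality in Fourier space, $s\mapsto\lambda_s^{1/s}$ is
nondecreasing for every open set. Since $\beta_{m+1}\ge\Lambda_m^{1/m}$, we get
$$
\frac{\lambda_s(B)}{\lambda_s(\Omega)}
\le\frac{\big(2^{n/2}\Lambda_{m+1}\big)^{s/(m+1)}}{\Lambda_m^{s/m}}
=\Big(\frac{2^{n/2}\,\beta_{m+1}}{\Lambda_m^{1/m}}\Big)^{s/(m+1)}
\le\frac{2^{n/2}\,\beta_{m+1}}{\Lambda_m^{1/m}} .
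$$
Finally, $\beta_k/k^2$ is nonincreasing in $k$, and therefore
$$
\frac{\beta_{m+1}}{\Lambda_m^{1/m}}\le\Big(\frac{(m+1)^m}{m!}\Big)^{2/m}
=\Big(\prod_{k=1}^m\big(1+\tfrac1k\big)^k\Big)^{2/m}<e^2 .
$$
This proves the second claim.
\end{proof}

\end{document}
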